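\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\Diff}{{\rm Diff}_+(\mathbb S)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[The Weil--Petersson class and conformal nets]
{The Weil--Petersson class and conformal nets: maximal symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A chiral conformal field theory, described as a conformal net of von Neumann algebras on the circle, is covariant under smooth diffeomorphisms by definition. We determine all orientation-preserving homeomorphisms under which it is covariant. For every nontrivial conformal net, they are exactly the Weil--Petersson homeomorphisms. No regularity of the homeomorphism is assumed, and no relation between the implementing unitary and the stress tensor. We also prove that every irreducible positive energy representation of the diffeomorphism group extends continuously to the Weil--Petersson class. In particular, this class is identified, as a topological group, with the closure of the diffeomorphism group in the projective unitary group of any such net.
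\end{abstract}

\maketitle

\section{Introduction}

The Weil--Petersson class $W_2$ consists of the homeomorphisms of the unit circle $\mathbb S$ that extend quasiconformally to the disk with a complex dilatation square integrable for the hyperbolic area. Its theory goes back to Cui \cite{Cu} and to Takhtajan and Teo \cite{TT}. Shen \cite{Sh} proved that $h \in W_2$ exactly when $h$ is absolutely continuous and $\log h' \in H^{1/2}$. Wei and Matsuzaki \cite{WM} showed that the logarithm of the derivative is a holomorphic coordinate on the space of Weil--Petersson curves, and that the $p$-Weil--Petersson classes $W_p$ have the same analytic and group structure for all $p>1$. Many other descriptions of $W_2$ are now known through the work of Bishop \cite{Bi} and Wang \cite{Wa}; see \cite{Wa2} for a recent survey.

This class has its origin in string theory. The K\"ahler metric on the quotient of the smooth diffeomorphism group $\Diff$ by the M\"obius group arose in the work of Bowick and Rajeev \cite{BR} and of Kirillov and Yuriev \cite{KY}, and Nag and Verjovsky \cite{NV} identified it with the Weil--Petersson metric. Radnell, Schippers and Staubach \cite{RSS} have advocated $W_2$ as the right regularity class for conformal field theory. This suggests a definite question: which homeomorphisms of the circle are symmetries of a chiral conformal field theory?

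We work with conformal nets, the operator algebraic formulation of these theories. A conformal net assigns to each interval $I \subset \mathbb S$ a von Neumann algebra $\A(I)$ on a Hilbert space $\HH$, covariantly under a projective unitary representation $V$ of $\Diff$. The axioms are recalled in Section 2. The examples include the free boson, the Virasoro nets, the loop group nets and the moonshine net.

For the free boson, Shale's criterion \cite{Sha} and the Hilbert--Schmidt characterization of $W_2$ in \cite{TT, HS} show that the linear action of a quasisymmetric homeomorphism on the field is unitarily implemented exactly for $W_2$. A general net has no such linear structure, and much less has been known. Carpi and Weiner \cite{CW} proved that the stress tensor is essentially self-adjoint on vector fields with $\sum |n|^{3/2}|\hat f(n)|<\infty$. Carpi, Del Vecchio, Iovieno and Tanimoto \cite{CDIT} extended positive energy representations and the covariance of nets to Sobolev diffeomorphisms of class $H^s$ for $s>3$. Del Vecchio, Iovieno and Tanimoto \cite{DIT} reached $s>2$ for the vacuum representations of integer central charge, and used homeomorphisms whose derivative has a jump to construct solitons.

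In this paper, we answer the question for all conformal nets.

\begin{theorem}\label{main}
Let $\A$ be a nontrivial conformal net on $\HH$, and let $h$ be an orientation-preserving homeomorphism of $\mathbb S$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $h$ belongs to $W_2$.
\item[(b)] There is a unitary operator $U$ on $\HH$ such that $U\A(I)U^*=\A(h(I))$ for every interval $I$.
\item[(c)] Every point of $\mathbb S$ lies in an interval $I_0$ for which there is a $*$-isomorphism $\A(I_0) \to \A(h(I_0))$ that maps $\A(I)$ onto $\A(h(I))$ for every interval $I \subset I_0$.
\end{enumerate}
\end{theorem}

We say that the operator $U$ in (b) {\it implements} $h$. The answer depends neither on the net nor on its central charge, and it singles out the exponent $2$ among the classes $W_p$. For example, every diffeomorphism of class $H^s$ with $s>3/2$ is a symmetry of every net. The diffeomorphism of class $C^{1,1/2}$ given by $\log h'(x)=\sum_{k \geq 1} 2^{-k/2}\cos 2^kx+{\rm const}$ is a symmetry of none.

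The implication (a) $\Rightarrow$ (b) comes from the next result. Its proof in Section 3 is short, and consists in moving along straight segments in the coordinate $\log h'$.

\begin{theorem}\label{extension}
Every irreducible positive energy representation of $\Diff$, and the representation $V$ of every conformal net, extends uniquely to a strongly continuous projective unitary representation of $W_2$.
\end{theorem}

The main part of the paper is the converse. Its difficulty is that $U$ need not have anything to do with $V$. For instance, the local gauge transformations of a loop group net implement the identity but do not preserve the stress tensor. Moreover, a circle homeomorphism outside $W_2$ can be arbitrarily close to M\"obius transformations on all small intervals. We must therefore detect the divergence of a sum over all positions and scales, using the local algebras alone.

In Section 4, we recover the cross ratio of two intervals from the vacuum state by a convex minimization problem. The minimizer gives a bounded local operator that responds to a distortion of the cross ratio to first order. In Section 5, we show that these operators create almost orthogonal vectors from the vacuum, as wavelets do. In Section 6, we compare the vacuum with its pull-back by $U$. The first order terms are square summable by Bessel's inequality. The errors become square summable once a suitable small hole is removed at each position and scale. Then $h$ has square summable deviations from M\"obius transformations, and the Appendix converts this into a quasiconformal extension.

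The dependence of vacuum correlations on the cross ratio is familiar from the study of mutual information (see Longo and Xu \cite{LX}), and the comparison of two vacua on small intervals was used by Weiner \cite{We}. Square summable approximation by M\"obius transformations appears in Diaf, Moriani, Sma\"i, Smith and Trebeschi \cite{DMSST} as an analogue of the $\beta$-numbers in \cite{Bi}.

Finally, the net also determines the topology of $W_2$. Let ${\rm PU}(\HH)$ be the projective unitary group with the strong topology. Let ${\rm Aut}(\A) \subset {\rm PU}(\HH)$ consist of the classes of unitaries implementing orientation-preserving homeomorphisms, and let $K(\A)$ be the subgroup implementing the identity. We prove the following in Section 7.

\begin{theorem}\label{closure}
For every nontrivial conformal net, the extended representation $V$ is a homeomorphism of $W_2$ onto the closure of $V(\Diff)$ in ${\rm PU}(\HH)$. Moreover, ${\rm Aut}(\A)$ is closed, and is isomorphic to $K(\A) \rtimes W_2$ as a topological group.
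\end{theorem}

\section{The Weil--Petersson class and conformal nets}

When we differentiate circle maps, we identify $\mathbb S$ with $\mathbb R/2\pi\mathbb Z$, and we put
$\Vert u \Vert_{1/2}^2=\sum_{n} |n||\hat u(n)|^2$.
Let $H^{1/2}_{\mathbb R}$ be the space of real functions with $\Vert u \Vert_{1/2}<\infty$, modulo constants. We use the following known results; see \cite{Sh, TT, GBR}, and \cite[Section 6]{WM} for their counterparts on the line.

\begin{proposition}\label{WP}
$(1)$ An orientation-preserving homeomorphism $h$ belongs to $W_2$ if and only if it is absolutely continuous and $\log h' \in H^{1/2}_{\mathbb R}$. The map $h \mapsto (\log h', h(0))$ is a bijection of $W_2$ onto $H^{1/2}_{\mathbb R} \times \mathbb S$. The induced topology makes $W_2$ a topological group, and is finer than the uniform topology.

$(2)$ There are $\tau_0, C_0>0$ such that $\Vert u \circ h^{-1} \Vert_{1/2} \leq C_0 \Vert u \Vert_{1/2}$ for all $u$ and all $h \in W_2$ with $\Vert \log h' \Vert_{1/2} \leq \tau_0$.
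\end{proposition}

Part (2) holds because such $h$ are uniformly quasisymmetric by the John--Nirenberg inequality, so that \cite[Theorem 3.1]{NS} applies. By part (1), $W_2$ is a Polish group in which $\Diff$ is dense. Also, membership in $W_2$ is local: a homeomorphism that agrees with an element of $W_2$ near each point belongs to $W_2$.

An {\it interval} of $\mathbb S$ is an open connected subset that is neither empty nor dense. Inner products are linear in the second variable.

\begin{definition}
A {\it conformal net} is a family of von Neumann algebras $\A(I)$ on a separable Hilbert space $\HH$, indexed by the intervals, together with a continuous homomorphism $V:\Diff \to {\rm PU}(\HH)$, satisfying the following conditions.
\begin{enumerate}
\item $\A(I) \subset \A(J)$ if $I \subset J$, and $\A(I)$ commutes with $\A(J)$ if $I \cap J=\emptyset$.
\item $V(g)\A(I)V(g)^*=\A(g(I))$, and $V(g)$ commutes with $\A(I)$ if $g|_I={\rm id}$.
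\item On the M\"obius group, $V$ is given by a unitary representation in which the generator $L_0$ of the rotations is nonnegative. Its fixed vectors are the multiples of a unit vector $\Omega$, which is cyclic for the algebra generated by all $\A(I)$.
\end{enumerate}
The net is {\it nontrivial} if $\dim \HH>1$. We assume this throughout.
\end{definition}

The vacuum state is $\omega(A)=\langle \Omega, A\Omega \rangle$, and we write
$$
\xi(A)=(A-\omega(A))\Omega.
$$
For an open set $R$, the algebra $\A(R)$ is generated by the $\A(I)$ with $I \subset R$. From Section 4 on, we also identify $\mathbb S$ with $\mathbb R \cup \{\infty\}$ by a M\"obius transformation.

We need the following standard consequences of the axioms. See \cite{GF}, \cite{FJ} and \cite[Chapter 3]{CKLW}; property (F4) is the theorem of Morinelli, Tanimoto and Weiner \cite{MTW}.
\begin{enumerate}
\item[(F1)] The vector $\Omega$ is cyclic and separating for each $\A(I)$. The algebra $\A(I)$ is a factor, and is generated by the $\A(J)$ with $\overline J \subset I$.
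\item[(F2)] For each $x \in \mathbb S$, we have $\bigcap_{I \ni x} \A(I)=\mathbb C$.
\item[(F3)] The kernel of $L_0$ is $\mathbb C\Omega$. The translations of $\mathbb R$ are represented by $e^{itP}$ with $P \geq 0$.
\item[(F4)] If $I$ and $J$ have disjoint closures, then multiplication extends to a normal isomorphism $\A(I) \mathbin{\overline\otimes} \A(J) \to \A(I \cup J)$.
\item[(F5)] The eigenvectors of $L_0 \geq 0$ span a dense subspace, which carries operators $L_n$ satisfying $L_{-n} \subset L_n^*$ and
$$
[L_n,L_k]=(n-k)L_{n+k}+\frac{c}{12}(n^3-n)\delta_{n+k,0}.
$$
For a smooth real vector field $f$, the stress tensor $T(f)=\sum \hat f(n)L_n$ is essentially self-adjoint there, and $V({\rm Exp}\, f)$ is the class of $e^{iT(f)}$.
\end{enumerate}
Property (F5) also holds for every irreducible positive energy representation of $\Diff$ (see \cite{GW, CDIT}).

A {\it box} is a pair $B=(I,J)$ of intervals with disjoint closures. We set $\A(B)=\A(I \cup J)$. The Liouville measure
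$$
\ell(B)=\ell(I,J)=\int_I\!\int_J \frac{|dz||dw|}{|z-w|^2}
$$
determines $B$ up to a M\"obius transformation. On the line,
\begin{equation}\label{crossratio}
\ell((a,b),(c,d))=\log \frac{(c-a)(d-b)}{(c-b)(d-a)} \qquad (a<b<c<d).
\end{equation}

\begin{lemma}\label{small}
For every normal functional $\rho$ on $B(\HH)$, the norm of $\rho-\rho(1)\omega$ on $\A(I)$ tends to $0$ uniformly as the length of $I \subset \mathbb S$ tends to $0$.
\end{lemma}

\begin{proof}
Otherwise, there are intervals $I_n$ shrinking to a point and contractions $A_n \in \A(I_n)$ on which this functional stays away from $0$. A weak cluster point of $A_n$ is a scalar by (F2), and the functional vanishes on it. This is a contradiction.
\end{proof}

The next estimate is the conformal cluster theorem of Fredenhagen and J\"or\ss\ \cite{FJ}. We recall the argument, since we need the vector norms on the right side.

\begin{lemma}\label{cluster}
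For a box $(I,J)$ and self-adjoint $A_1 \in \A(I)$, $A_2 \in \A(J)$,
$$
|\langle \xi(A_1),\xi(A_2) \rangle| \leq 2\ell(I,J) \Vert \xi(A_1) \Vert \Vert \xi(A_2) \Vert.
$$
\end{lemma}

\begin{proof}
We may assume that $\ell=\ell(I,J) \leq 1/2$, that $\xi_j=\xi(A_j)$ are unit vectors, and that $I$ and $J$ are arcs of length $2\theta$ centered at $\pm 1$. Then $\tan^2 \theta=e^\ell-1<1$. Define $F(z)=\langle \xi_1, z^{L_0}\xi_2 \rangle$ for $|z|<1$ and $F(z)=\langle \xi_2, z^{-L_0}\xi_1 \rangle$ for $|z|>1$. By locality, the boundary values agree at $e^{it}$ for $|t|<\pi-2\theta$. In the variable $w=(z-1)/(z+1)$, the function $F$ is thus holomorphic and bounded by $1$ on $|w|<\cot \theta$. It vanishes at $w=\pm 1$ by (F3). The Schwarz lemma bounds its value at $w=0$ by $\tan^2\theta \leq 2\ell$.
\end{proof}

\section{Extension of positive energy representations}

\begin{proof}[Proof of Theorem \ref{extension}]
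We use only (F5). Let $v$ be an eigenvector of $L_0$. The vectors $L_nv$ are mutually orthogonal, and vanish for large positive $n$. The commutation relation for $[L_n,L_{-n}]$ gives $\Vert L_nv \Vert^2 \leq C_v(1+|n|^3)$. If a vector field $f$ vanishes at $0$, then $|\hat f(0)| \leq \sum_{n \neq 0}|\hat f(n)| \leq C \Vert f' \Vert_{1/2}$, and hence
\begin{equation}\label{stress}
\Vert T(f)v \Vert \leq C_v \Vert f' \Vert_{1/2}.
\end{equation}
For a finite set $\mathcal V$ of eigenvectors, put
$$
\nu(U)=\min_{|\lambda|=1} \max_{v \in \mathcal V} \Vert Uv-\lambda v \Vert.
$$
This function is continuous on ${\rm PU}(\HH)$ and satisfies $\nu(U_1U_2) \leq \nu(U_1)+\nu(U_2)$. A sequence tends to the identity of ${\rm PU}(\HH)$ if $\nu$ tends to $0$ along it for every $\mathcal V$.

Let $g \in \Diff$ fix $0$, and suppose that $u=\log g'$ satisfies $\Vert u \Vert_{1/2} \leq \tau_0$. For $0 \leq t \leq 1$, let $g_t$ be the diffeomorphism fixing $0$ with $\log g_t'=tu+c_t$, where $c_t$ is a constant. Its velocity $f_t=\dot g_t \circ g_t^{-1}$ satisfies
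$$
f_t(0)=0, \qquad f_t'=u \circ g_t^{-1}+\dot c_t.
$$
Hence $\Vert f_t' \Vert_{1/2} \leq C_0 \Vert u \Vert_{1/2}$ by Proposition \ref{WP}. In the $C^\infty$ topology, $g$ is the limit of the products
${\rm Exp}(f_{(N-1)/N}/N) \circ \cdots \circ {\rm Exp}(f_0/N)$.
By \eqref{stress}, the image under $V$ of each factor has $\nu \leq C_{\mathcal V}\Vert u \Vert_{1/2}/N$. Therefore,
$$
\nu(V(g)) \leq C_{\mathcal V} \Vert \log g' \Vert_{1/2}.
$$

A general diffeomorphism differs from one fixing $0$ by a rotation. Thus $V$ is continuous at the identity, and so everywhere on $\Diff$, for the topology of $W_2$. A continuous homomorphism from a dense subgroup into a Polish group extends uniquely to a continuous homomorphism of the whole group, because Polish groups are complete in the two-sided uniformity.
\end{proof}

\begin{lemma}\label{limit}
Suppose that $U_n$ implements $h_n$, that $U_n$ converges strongly to a unitary $U$, and that $h_n$ converges uniformly to a homeomorphism $h$. Then $U$ implements $h$.
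\end{lemma}

\begin{proof}
If $\overline J \subset I$, then $h_n(J) \subset h(I)$ for large $n$, so that $U\A(J)U^* \subset \A(h(I))$. By (F1), $U\A(I)U^* \subset \A(h(I))$. The same argument for the inverses gives equality.
\end{proof}

It follows that $V(h)$ implements $h$ for every $h \in W_2$. This proves (a) $\Rightarrow$ (b) in Theorem \ref{main}. Since (b) $\Rightarrow$ (c) is trivial, it remains to prove (c) $\Rightarrow$ (a).

\section{A variational invariant of two intervals}

Let $B=(I,J)$ be a box. We identify $\A(B)$ with $\A(I) \mathbin{\overline\otimes} \A(J)$ by (F4). For a normal functional $\rho$ on $\A(B)$, we denote its restrictions to the two factors by $\rho_I$ and $\rho_J$, and put $\rho^\otimes=\rho_I \otimes \rho_J$.

We call a self-adjoint $Z \in \A(B)$ {\it admissible} if $1/2 \leq Z \leq 2$. For a faithful normal state $\rho$, define
$$
e_\rho(Z)=\rho(Z)+\rho^\otimes(Z^{-1}), \qquad e(\rho,B)=\inf\, \{e_\rho(Z) \mid Z \text{ is admissible}\}.
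$$
This is a truncated form of Alberti's formula \cite{Al} for the transition probability between $\rho$ and $\rho^\otimes$. For two states, we have
\begin{equation}\label{lipschitz}
|e_{\tilde \rho}(Z)-e_\rho(Z)| \leq 6\Vert \tilde \rho-\rho \Vert, \qquad |e(\tilde \rho,B)-e(\rho,B)| \leq 6\Vert \tilde \rho-\rho \Vert.
\end{equation}
The derivative of $e_\rho(Z)$ with respect to $\rho$ is represented by the self-adjoint operator
$$
X_\rho[Z]=Z+({\rm id} \otimes \rho_J)(Z^{-1})+(\rho_I \otimes {\rm id})(Z^{-1}) \in \A(B),
$$
whose norm is at most $6$. More precisely, for $\delta=\tilde \rho-\rho$,
\begin{equation}\label{expansion}
e_{\tilde \rho}(Z)-e_\rho(Z)=\delta(X_\rho[Z])+\delta^\otimes(Z^{-1}).
\end{equation}

\begin{lemma}\label{convex}
The infimum $e(\rho,B)$ is attained at a unique admissible operator. For any admissible $Z_0$ and $Z_1$,
\begin{equation}\label{stable}
\rho\big((X_\rho[Z_0]-X_\rho[Z_1])^2\big) \leq 36\big(e_\rho(Z_0)+e_\rho(Z_1)-2e(\rho,B)\big).
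\end{equation}
\end{lemma}

\begin{proof}
Let $s=e_\rho(Z_0)+e_\rho(Z_1)-2e(\rho,B)$ and $D=Z_0^{-1}-Z_1^{-1}$. We have
$$
\frac{Z_0^{-1}+Z_1^{-1}}{2}-\Big(\frac{Z_0+Z_1}{2}\Big)^{-1}=\frac12 D(Z_0^{-1}+Z_1^{-1})^{-1}D \geq \frac18 D^2.
$$
Testing the infimum with $(Z_0+Z_1)/2$ gives $\rho^\otimes(D^2) \leq 4s$. Exchanging the roles of $Z_j$ and $Z_j^{-1}$ gives $\rho((Z_0-Z_1)^2) \leq 4s$. Since $\rho$ is faithful, a minimizing sequence converges strongly, and so do the inverses. This proves existence and uniqueness. The Kadison--Schwarz inequality yields
$\rho\big((({\rm id} \otimes \rho_J)(D))^2\big) \leq \rho^\otimes(D^2)$,
and similarly for $\rho_I \otimes {\rm id}$. The triangle inequality for the three terms of $X_\rho$ now gives \eqref{stable}.
\end{proof}

We write $X(\rho,B)=X_\rho[Z]$ for the minimizer $Z$.

\begin{lemma}\label{firstorder}
Let $\rho$ and $\tilde \rho$ be faithful normal states on $\A(B)$. Put $\delta=\tilde \rho-\rho$, $X=X(\rho,B)$, $\tilde X=X(\tilde \rho,B)$ and $Y=X-\tilde X$. Then
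\begin{gather*}
|e(\tilde \rho,B)-e(\rho,B)| \leq |\delta(X)|+|\delta(\tilde X)|+2\Vert \delta \Vert^2, \\
\rho(Y^2)+\tilde \rho(Y^2) \leq C\Vert \delta \Vert
\end{gather*}
for an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $Z$ and $\tilde Z$ be the minimizers. Using $Z$ as a competitor for $\tilde \rho$, we get $e(\tilde \rho,B)-e(\rho,B) \leq \delta(X)+2\Vert \delta \Vert^2$ from \eqref{expansion}. The first assertion follows by symmetry.

By \eqref{lipschitz}, $e_\rho(\tilde Z)-e(\rho,B) \leq 12\Vert \delta \Vert$. Thus \eqref{stable} gives $\rho((X-X_\rho[\tilde Z])^2) \leq C\Vert \delta \Vert$. Since $\Vert X_\rho[\tilde Z]-\tilde X \Vert \leq 4\Vert \delta \Vert$ and $\Vert \delta \Vert \leq 2$, we obtain $\rho(Y^2) \leq C\Vert \delta \Vert$. The estimate for $\tilde \rho$ is symmetric.
\end{proof}

These constructions depend only on the two algebras and the state. By M\"obius covariance, there is a function $m$ on $(0,\infty)$ such that
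$$
e(\omega,B)=2-m(\ell(B)).
$$

\begin{lemma}\label{mfunction}
The function $m$ is positive, nondecreasing and locally Lipschitz, and $m(t) \to 0$ as $t \to 0$.
\end{lemma}

\begin{proof}
Enlarging a box enlarges the set of admissible operators, so $m$ is nondecreasing. The choice $Z=1$ shows that $m \geq 0$. If $Z=1$ were the minimizer, differentiation would give $\omega=\omega^\otimes$ on $\A(B)$. Then $\xi(A)$ would be orthogonal to $\A(J)\Omega$ for all $A \in \A(I)$, which contradicts (F1). Hence $m>0$.

Given $B$, take a smooth vector field $f$ whose flow $g_t$ fixes three of the endpoints and moves the fourth with nonzero speed. Then $\ell(g_t(B))$ has nonzero derivative at $t=0$. Since $e(\omega,g_t(B))=e(\omega \circ \Ad V(g_t),B)$, (F5) and \eqref{lipschitz} give
$$
|e(\omega,g_t(B))-e(\omega,g_s(B))| \leq 12|t-s| \Vert T(f)\Omega \Vert.
$$
Thus $m$ is locally Lipschitz.

Finally, fix a box $(I,J_0)$ and approximate $\omega$ on its algebra, within $\varepsilon$ in norm, by a finite sum $\sum \alpha_k \otimes \beta_k$ of normal product functionals. Put $\alpha=\sum \beta_k(1)\alpha_k$, so that $\Vert \alpha-\omega_I \Vert \leq \varepsilon$. If $J \subset J_0$ is short enough, Lemma \ref{small} shows that $\omega$ is within $2\varepsilon$ of $\alpha \otimes \omega_J$ on $\A(I \cup J)$, and hence within $3\varepsilon$ of $\omega^\otimes$. As $Z+Z^{-1} \geq 2$, this gives $m(\ell(I,J)) \leq 6\varepsilon$.
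\end{proof}

We call a box $B$ {\it regular} if $m$ has a positive derivative at $\ell(B)$. We do not need to know which boxes are regular, because of the following lemma.

\begin{lemma}\label{regular}
Let $I$ and $J=(c,d)$ be bounded intervals in $\mathbb R$ at distance at least $1$. There are finitely many regular boxes $(I,J_k)$ with $J_k \subset (c,d+1/4)$, and a choice of signs, such that $1_J=\sum_k \pm 1_{J_k}$ outside a finite set.
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ such that $\ell(I,(x,x+1/4))>\varepsilon$ for all $x \in [c,d]$. By Lemma \ref{mfunction}, the set $G$ of points in $(0,\varepsilon)$ where $m'>0$ has positive measure. By the Steinhaus theorem, $G-G$ is a neighborhood of $0$. Divide $J$ into intervals $(a,b)$ so short that $\ell(I,(a,b))=s-t$ for some $s,t \in G$. There is $b' \in (b,b+1/4)$ with $\ell(I,(b,b'))=t$, and then $\ell(I,(a,b'))=s$. We use $(a,b')$ with the plus sign and $(b,b')$ with the minus sign.
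\end{proof}

\section{Almost orthogonality of local vectors}

We prove two Bessel inequalities. The first holds for arbitrary operators in separated regions. The second holds for the special operators $X(\omega,B)$, and allows the regions to be nested. In this section, $0<\eta \leq 1$, and the constants depend only on $\eta$ and the net.

\begin{definition}
A family of nonempty bounded open sets $R_k \subset \mathbb R$ is {\it $\eta$-separated} if the open neighborhoods $R_k^+$ of $R_k$ of radius $\eta \diam R_k$ are pairwise disjoint.
\end{definition}

\begin{lemma}\label{bessel}
Let $\{R_k\}$ be $\eta$-separated, and let $A_k \in \A(R_k)$ be self-adjoint. For every finitely supported sequence of complex numbers $a_k$,
$$
\Big\Vert \sum_k a_k \xi(A_k) \Big\Vert^2 \leq C \sum_k |a_k|^2 \Vert \xi(A_k) \Vert^2.
$$
Hence $\sum_k |\langle v,\xi(A_k) \rangle|^2 \leq C \Vert v \Vert^2 \sup_k \Vert \xi(A_k) \Vert^2$ for every $v \in \HH$.
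\end{lemma}

\begin{proof}
We may assume that the $\xi(A_k)$ are unit vectors. Let $D_k$ be the convex hull of $R_k$, with length $r_k$ and center $x_k$, and put $d_{kl}=\dist(D_k,D_l)$. We first show that
\begin{equation}\label{gram}
|\langle \xi(A_k),\xi(A_l) \rangle| \leq \frac{Cr_kr_l}{(r_k+r_l+d_{kl})^2}.
\end{equation}
Suppose that $r_l \leq r_k$. If $d_{kl} \geq r_k$, we apply Lemma \ref{cluster} to $(D_k,D_l)$. If $d_{kl}<r_k$ and $r_l \geq \eta r_k/4$, the estimate is trivial. In the remaining case, $D_l$ is at distance at least $3\eta r_k/4$ from $R_k$, although it may lie in a gap of $R_k$. Then $R_k$ is contained in an interval $J$ through $\infty$ at distance $\eta r_k/2$ from $D_l$. Since $\ell(D_l,J) \leq 4r_l/(\eta r_k)$, Lemma \ref{cluster} again gives \eqref{gram}.

The set $R_l^+$ has measure at least $\eta r_l$, so the right side of \eqref{gram} is at most
$$
C\int_{R_l^+} \frac{r_k\,dx}{(r_k+|x-x_k|)^2}.
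$$
As the $R_l^+$ are disjoint, the sum over $l$ is bounded. The Schur test gives the first inequality, and the second follows by duality.
\end{proof}

For a box $B=(I,J)$ of bounded intervals in $\mathbb R$, put $r_B=\diam(I \cup J)$ and $X_B=X(\omega,B)$.

\begin{definition}
A family $\mathcal B$ of such boxes is {\it $\eta$-uniform} if $|I|$, $|J|$ and $\dist(I,J)$ are at least $\eta r_B$ for every $B=(I,J) \in \mathcal B$, and every bounded interval $D$ contains at most $1/\eta$ members with $r_B \geq |D|/10$.
\end{definition}

\begin{proposition}\label{wavelet}
If $\mathcal B$ is $\eta$-uniform, then
$\sum_{B \in \mathcal B} |\langle v,\xi(X_B) \rangle|^2 \leq C\Vert v \Vert^2$
for every $v \in \HH$.
\end{proposition}

\begin{proof}
We may assume that $\mathcal B$ is finite. For $n \in \mathbb Z$, let $\mathcal B_n$ consist of the members with $r \leq r_B<2r$, where $r=2^{-n}$. Define $S_n:\ell^2(\mathcal B_n) \to \HH$ by $S_na=\sum a_B\xi(X_B)$. The $r$-neighborhoods of the convex hulls of these boxes split into a bounded number of separated families. Hence $\Vert S_n \Vert \leq C$ by Lemma \ref{bessel}. We will prove that
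\begin{equation}\label{frequency}
\Vert (1-e^{-sP})S_n \Vert \leq C(s/r)^{1/2}, \qquad \Vert e^{-sP}S_n \Vert \leq C(r/s)^{1/2} \qquad (s>0).
\end{equation}

Let $B=(I,J) \in \mathcal B_n$ and $|t| \leq \eta r/4$. Both $B$ and $B+t$ are contained in the box $\hat B=(I \cup (I+t),J \cup (J+t))$. Their Liouville measures lie in a fixed compact subset of $(0,\infty)$, and $\ell(\hat B)-\ell(B) \leq C|t|/r$. The minimizers for $B$ and $B+t$ are admissible for $\hat B$, and neither $e_\omega(Z)$ nor $X_\omega[Z]$ changes when we regard $Z$ in the larger algebra. Thus \eqref{stable} and Lemma \ref{mfunction} give
$$
\Vert \xi(X_{B+t}-X_B) \Vert^2 \leq 72\big(m(\ell(\hat B))-m(\ell(B))\big) \leq C|t|/r.
$$
Uniqueness of the minimizer implies that $\xi(X_{B+t})=e^{itP}\xi(X_B)$. Applying Lemma \ref{bessel} to the operators $X_{B+t}-X_B$, we obtain
$\Vert (1-e^{itP})S_n \Vert \leq C(|t|/r)^{1/2}$.
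This also holds for $|t|>\eta r/4$, because $\Vert S_n \Vert \leq C$. Since $P \geq 0$,
$$
e^{-sP}=\frac{1}{\pi}\int_{\mathbb R} e^{itP}\frac{s\,dt}{s^2+t^2},
$$
and the first estimate in \eqref{frequency} follows.

For $B,B' \in \mathcal B_n$, let $b$ and $b'$ be the centers of their convex hulls. The function $F(z)=\langle \xi(X_B),e^{izP}\xi(X_{B'}) \rangle$ is bounded and holomorphic on the upper half-plane, and continuous up to $\mathbb R$. By Lemma \ref{cluster}, $(z-b+b'+ir)^2F(z)$ is bounded by $Cr^2$ on $\mathbb R$. By the Phragm\'en--Lindel\"of principle, the same bound holds on the half-plane. At $z=2is$, this reads
$$
|\langle e^{-sP}\xi(X_B),e^{-sP}\xi(X_{B'}) \rangle| \leq \frac{Cr^2}{(b-b')^2+(s+r)^2}.
$$
Each interval of length $r$ contains a bounded number of the centers $b'$, so the sum over $B'$ is at most $Cr/s$. The Schur test gives the second estimate in \eqref{frequency}.

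For $n \leq k$, take $s=2^{-(n+k)/2}$. Then
$$
\Vert S_n^*S_k \Vert \leq \Vert (1-e^{-sP})S_n \Vert \Vert S_k \Vert+\Vert S_n \Vert \Vert e^{-sP}S_k \Vert \leq C2^{-(k-n)/4}.
$$
Consequently, $\Vert \sum_n S_na_n \Vert^2 \leq C\sum_n \Vert a_n \Vert^2$, which is the dual form of the assertion.
\end{proof}

\section{Square summability of the distortion}

In this section, we prove (c) $\Rightarrow$ (a) in Theorem \ref{main}. Since membership in $W_2$ is local, it suffices to show that $h$ agrees with an element of $W_2$ near a given point.

Take $I_0$ around this point as in (c). An isomorphism between von Neumann algebras with cyclic and separating vectors is spatial. Thus there is a unitary $U$ with $U\A(I)U^*=\A(h(I))$ for all $I \subset I_0$. Composing with M\"obius transformations on both sides, we may assume that the given point is $0$, that $[-3,3] \subset I_0$, and that $h(\infty)=\infty$. The constants below may depend on $h$, $U$ and the net. We put
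$$
\tilde \Omega=U^*\Omega, \quad \tilde \omega=\omega \circ \Ad U, \quad \tilde \xi(A)=(A-\tilde \omega(A))\tilde \Omega, \quad \delta=\tilde \omega-\omega.
$$
Then $\tilde \xi(A)=U^*\xi(UAU^*)$. For a box $B$ in $(-3,3)$, the isomorphism $\Ad U$ carries the minimization problem for $(\tilde \omega,B)$ to that for $(\omega,h(B))$. Hence
\begin{equation}\label{transport}
e(\tilde \omega,B)=2-m(\ell(h(B))), \qquad \tilde X_B:=X(\tilde \omega,B)=U^*X_{h(B)}U.
\end{equation}
The quantity to be estimated is
$$
\Delta(B)=\ell(h(B))-\ell(B).
$$
It is additive under the decompositions in Lemma \ref{regular}.

\begin{lemma}\label{crude}
$(1)$ Let $B_0$ be a regular box of bounded intervals. For $B=x+rB_0$ with $|x| \leq 5/2$ and $r>0$ sufficiently small,
$$
|\Delta(B)| \leq C(B_0)\,|e(\tilde \omega,B)-e(\omega,B)|,
$$
and both sides tend to $0$ uniformly as $r \to 0$.
$(2)$ The map $h$ is quasisymmetric on $[-2,2]$.
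\end{lemma}

\begin{proof}
By Lemma \ref{small}, \eqref{lipschitz} and \eqref{transport}, the difference $m(\ell(h(B)))-m(\ell(B_0))$ tends to $0$ uniformly. Since $m$ is monotone and has a positive derivative at $\ell(B_0)$, (1) follows.

By (1) and Lemma \ref{regular}, we have $\Delta(x+rB_0) \to 0$ also for $B_0=((0,1),(2,3))$. Let $\alpha$, $\beta$, $\gamma$ be the lengths of the images of three consecutive intervals of length $r$. By \eqref{crossratio},
$$
\frac{\alpha\gamma}{\beta(\alpha+\beta+\gamma)} \to \frac13.
$$
Thus $\alpha,\gamma \geq \beta/4$ for small $r$, and adjacent intervals of equal small length have images of comparable length. For lengths bounded below, this holds by compactness.
\end{proof}

By quasisymmetry, $h$ maps an $\eta$-separated family with all $R_k^+ \subset [-2,2]$ to an $\eta'$-separated family, and an $\eta$-uniform family in $[-2,2]$ to an $\eta'$-uniform family. Here $\eta'$ depends only on $\eta$ and $h$. Therefore, {\it for these families, Lemma \ref{bessel} and Proposition \ref{wavelet} also hold with $\tilde \xi$ and $\tilde X_B$ in place of $\xi$ and $X_B$}.

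By (F1), there is an operator $w$ in the commutant of $\A((-2,2))$ such that $\langle w\tilde \Omega,\Omega \rangle=1$. Fix it, and put $v=w\tilde \Omega$ and $\tilde v=w^*\Omega$. For self-adjoint $A \in \A((-2,2))$, we have $\langle v,A\Omega \rangle=\langle A\tilde \Omega,\tilde v \rangle$. Subtracting the means, we obtain
\begin{equation}\label{identity}
\delta(A)=\langle v,\xi(A) \rangle-\langle \tilde \xi(A),\tilde v \rangle.
\end{equation}

We measure the difference of the two states on an open set $R \subset (-2,2)$ by
$$
E(R)=\sup\, \{\delta(A)^2 \mid A=A^* \in \A(R),\ \Vert \xi(A) \Vert^2+\Vert \tilde \xi(A) \Vert^2 \leq 1\}.
$$
By \eqref{identity}, $E(R) \leq \Vert v \Vert^2+\Vert \tilde v \Vert^2$. Testing with self-adjoint contractions shows that
\begin{equation}\label{norm}
\Vert \delta|_{\A(R)} \Vert^2 \leq 2E(R).
\end{equation}

\begin{lemma}\label{superadditive}
Let $\{R_k\}$ be a finite $\eta$-separated family of subsets of $R$ with $R_k^+ \subset [-2,2]$. Then $\sum_k E(R_k) \leq C(\eta)E(R)$.
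\end{lemma}

\begin{proof}
Take $A_k \in \A(R_k)$ as in the definition of $E(R_k)$. Put $s=\sum \delta(A_k)^2$ and $A=\sum \delta(A_k)A_k$. Then $\delta(A)=s$, and Lemma \ref{bessel} for both states gives $\Vert \xi(A) \Vert^2+\Vert \tilde \xi(A) \Vert^2 \leq Cs$. Hence $s^2 \leq CsE(R)$. Take the supremum over the $A_k$.
\end{proof}

The value of $E$ on intervals shrinking to a point may tend to $0$ very slowly. This is the reason for removing a hole at each scale. Fix a power of two $r_0 \leq 1/200$, and let $\mathcal D$ be the family of dyadic intervals $Q=[x_Q,x_Q+r_Q) \subset [-1,1)$ with $r_Q \leq r_0$. For $Q \in \mathcal D$ and $p \in (r_Q/8)\mathbb Z$, set
$$
Q^*=(x_Q-25r_Q,x_Q+25r_Q), \qquad R(Q,p)=Q^* \setminus [p-r_Q/4,p+r_Q/4].
$$
There are finitely many such sets for each $Q$. We choose $p_Q$ minimizing $E(R(Q,p))$, and write
$$
R_Q=R(Q,p_Q), \qquad \lambda_Q=E(R_Q).
$$

\begin{lemma}\label{count}
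For every open set $R \subset (-2,2)$ and every $t>0$,
$$
\#\{Q \in \mathcal D \mid Q^* \subset R,\ \lambda_Q \geq t\} \leq CE(R)/t.
$$
\end{lemma}

\begin{proof}
Let $\mathcal F$ be a finite family of such intervals. By the one-third trick, there are two fixed dyadic grids such that the concentric double of each $Q^*$ lies in an interval $D_Q$ of one of them with $|D_Q| \leq 600r_Q$. The map $Q \mapsto D_Q$ has bounded multiplicity. Keeping a fixed proportion of $\mathcal F$, we may assume that the $D_Q$ are distinct, belong to the same grid, and have generations congruent modulo $14$.

The $D_Q$ form a finite forest under inclusion. The vertices with two or more children are fewer than the leaves, so at least half of the vertices have at most one child. For such a vertex $D_Q$, let $D_Q'$ be its child, or the empty set if it has none. The sets $D_Q \setminus D_Q'$ are pairwise disjoint. Since $|D_Q'| \leq r_Q/16$, we can choose $p \in (r_Q/8)\mathbb Z$ with $D_Q' \subset [p-r_Q/8,p+r_Q/8]$. Then the $r_Q/8$-neighborhood of $R(Q,p)$ lies in $D_Q \setminus D_Q'$.

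These sets $R(Q,p)$ therefore form a $1/400$-separated family in $R$. Each has $E(R(Q,p)) \geq \lambda_Q \geq t$ by the choice of $p_Q$, and Lemma \ref{superadditive} bounds their number.
\end{proof}

We now specify the boxes to be used. A {\it model box} is a pair $(I,J)$ in which $I$ is one of the four intervals $\pm(22,23)$, $\pm(23,24)$, and $J=(j,j+1) \subset (-20,20)$ with $j \in \mathbb Z$. For each of these finitely many boxes, we fix a decomposition into regular boxes $(I,J_k)$ by Lemma \ref{regular}.

A model box is {\it visible} for $Q$ if $x_Q+r_Q(I \cup J)$ is at distance at least $r_Q$ from $p_Q$. Let $\mathcal B_Q$ be the family of the boxes $x_Q+r_Q(I,J_k)$ arising from the visible model boxes. It has bounded cardinality, and all its members lie in
$$
R_Q^-=\{x \mid \dist(x,\mathbb R \setminus R_Q)>r_Q/4\}.
$$

\begin{proposition}\label{summable}
We have $\sum_{Q \in \mathcal D} \sum_{B \in \mathcal B_Q} \Delta(B)^2<\infty$.
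\end{proposition}

\begin{proof}
Discarding finitely many $Q$, we may assume that Lemma \ref{crude} (1) applies to all $B \in \mathcal B_Q$. Put $Y_B=X_B-\tilde X_B$. We use Lemma \ref{firstorder} and \eqref{norm}, and express $\delta(X_B)$ and $\delta(\tilde X_B)$ by \eqref{identity}. Since $\xi(\tilde X_B)=\xi(X_B)-\xi(Y_B)$ and $\tilde \xi(X_B)=\tilde \xi(\tilde X_B)+\tilde \xi(Y_B)$, this gives
\begin{equation}\label{five}
\begin{split}
|\Delta(B)| \leq C\big(&|\langle v,\xi(X_B) \rangle|+|\langle \tilde v,\tilde \xi(\tilde X_B) \rangle|+\lambda_Q \\
&+|\langle v,\xi(Y_B) \rangle|+|\langle \tilde v,\tilde \xi(Y_B) \rangle|\big),
\end{split}
\end{equation}
together with
\begin{equation}\label{Ysmall}
\Vert \xi(Y_B) \Vert^2+\Vert \tilde \xi(Y_B) \Vert^2 \leq C\lambda_Q^{1/2}.
\end{equation}

The boxes under consideration are dyadic copies of finitely many fixed boxes, so they form a uniform family. The first two terms in \eqref{five} are thus square summable by Proposition \ref{wavelet}, applied to the two states.

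The other three terms vanish if $\lambda_Q=0$. For $t$ a power of two, let $\mathcal F_t=\{Q \mid t \leq \lambda_Q<2t\}$. This family is empty for large $t$, and $\#\mathcal F_t \leq C/t$ by Lemma \ref{count}. Hence $\sum \lambda_Q^2<\infty$.

For the last two terms, we show that $\{R_Q^- \mid Q \in \mathcal F_t\}$ splits into a bounded number of separated families, independently of $t$. Say that $Q$ and $Q'$ in $\mathcal F_t$ are adjacent if the $r_Q/8$-neighborhood of $R_Q^-$ meets the $r_{Q'}/8$-neighborhood of $R_{Q'}^-$. Fix $Q$, and count the adjacent $Q'$ with $r_{Q'} \leq r_Q$. Those with $r_{Q'} \geq r_Q/400$ are bounded in number. All the others satisfy $(Q')^* \subset R_Q$. By Lemma \ref{count}, their number is at most
$$
CE(R_Q)/t=C\lambda_Q/t \leq 2C.
$$
We can therefore color $\mathcal F_t$, in the order of increasing length, with a bounded number of colors so that distinct adjacent intervals have different colors. Each color gives a $1/400$-separated family.

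Now Lemma \ref{bessel} for both states and \eqref{Ysmall} yield
$$
\sum_{Q \in \mathcal F_t} \sum_{B \in \mathcal B_Q} \big(|\langle v,\xi(Y_B) \rangle|^2+|\langle \tilde v,\tilde \xi(Y_B) \rangle|^2\big) \leq Ct^{1/2}.
$$
The sum over $t$ converges, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varepsilon_Q$ be the maximum of $|\Delta(x_Q+r_Q(I,J))|$ over the model boxes visible for $Q$. By Proposition \ref{summable} and the additivity of $\Delta$, we have $\sum \varepsilon_Q^2<\infty$. Decreasing $r_0$, we may assume that all $\varepsilon_Q$ are small.

Fix $Q$ and use the coordinate $(x-x_Q)/r_Q$ in the source. Let $q$ be the coordinate of $p_Q$. Put $(a_1,a_2,a_3)=(22,23,24)$ if $q \leq 0$, and $(a_1,a_2,a_3)=(-24,-23,-22)$ otherwise. Let $M_Q$ be the M\"obius transformation that agrees with $h$ at these three points.

Every integer $j$ with $|j| \leq 20$ and $|j-q| \geq 2$ is an endpoint of an interval $J$ for which both $((a_1,a_2),J)$ and $((a_2,a_3),J)$ are visible model boxes. The Liouville measures $\ell_1$ and $\ell_2$ of these two boxes determine the endpoints of $J$ smoothly. Indeed, in the M\"obius coordinate with $(a_1,a_2,a_3)=(1,\infty,0)$, any interval $J=(c,d)$ with $0<c<d<1$ satisfies $e^{\ell_1}=(1-c)/(1-d)$ and $e^{\ell_2}=d/c$, so that
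$$
c=\frac{e^{\ell_1}-1}{e^{\ell_1+\ell_2}-1}, \qquad d=e^{\ell_2}c.
$$
The map $M_Q^{-1} \circ h$ fixes $a_1,a_2,a_3$ and changes $\ell_1$ and $\ell_2$ by at most $\varepsilon_Q$. Hence it moves $j$ by at most $C\varepsilon_Q$.

In the original coordinate, we have shown that $|M_Q^{-1}(h(x))-x| \leq C\varepsilon_Qr_Q$ for all but at most four of the points $x=x_Q+jr_Q$ with $|j| \leq 20$. By Proposition \ref{gluing} in the Appendix, $h$ agrees near $0$ with an element of $W_2$. This proves (c) $\Rightarrow$ (a).
\end{proof}

\section{The topological group of symmetries}

\begin{proof}[Proof of Theorem \ref{closure}]
Let ${\rm Homeo}_+(\mathbb S)$ carry the uniform topology, and let $\mathcal G$ be the group of pairs $(h,[U])$ such that $U$ implements $h$. By Lemma \ref{limit}, it is closed in ${\rm Homeo}_+(\mathbb S) \times {\rm PU}(\HH)$, and so it is Polish.

We first show that the second projection is a closed embedding of $\mathcal G$. If $\A(I) \subset \A(J)$ and $I \not\subset J$, then an interval in $I \setminus \overline J$ gives a nontrivial central subalgebra of $\A(J)$, contrary to (F1). Hence $[U]$ determines $h$.

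Suppose that $U_n$ implements $h_n$ and converges strongly to a unitary $U$. If $\{h_n\}$ is not equicontinuous, then along a subsequence there are intervals $I_n$ shrinking to a point such that $h_n(I_n)$ contains a fixed interval $J$. For $A \in \A(J)$, the operators $U_n^*AU_n \in \A(I_n)$ converge strongly to $U^*AU$, which is a scalar by (F2). This contradicts nontriviality. The same argument applies to $\{h_n^{-1}\}$. Thus $\{h_n\}$ is relatively compact in ${\rm Homeo}_+(\mathbb S)$. Every cluster point is implemented by $U$, so $h_n$ converges. This proves that ${\rm Aut}(\A)$ is closed and isomorphic to $\mathcal G$.

By Theorem \ref{main}, the first projection defines a homomorphism $\Pi:{\rm Aut}(\A) \to W_2$. The inclusion of $W_2$ in ${\rm Homeo}_+(\mathbb S)$ is a continuous injection of Polish spaces, and hence a Borel isomorphism onto its image. Thus $\Pi$ is Borel, and it is continuous by the Pettis theorem (see \cite[Theorems 15.1 and 9.10]{Ke}).

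By Theorem \ref{extension}, $V$ is a continuous homomorphic section of $\Pi$. This gives the topological semidirect product. In particular, $V$ is a homeomorphism onto the closed set $\{x \mid x=V(\Pi(x))\}$, in which $V(\Diff)$ is dense.
\end{proof}

\begin{remark}
The group $K(\A)$ does depend on the net. For the free boson, it contains all Weyl operators. We expect that it is trivial for the Virasoro nets, in which case ${\rm Aut}(\A)$ would be $W_2$ itself, but we do not prove this here.
\end{remark}

\section{Appendix: Gluing of M\"obius transformations}

We prove the criterion used at the end of Section 6. It involves no operator algebras. The family $\mathcal D$ is as before, and $\mathbb U$ is the upper half-plane.

\begin{proposition}\label{gluing}
Let $h$ be an increasing homeomorphism of $\mathbb R$. Suppose that for each $Q \in \mathcal D$ there are $M_Q \in {\rm PSL}(2,\mathbb R)$ and $\varepsilon_Q \geq 0$ such that
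$$
|M_Q^{-1}(h(x))-x| \leq \varepsilon_Qr_Q
$$
for all but at most four of the points $x=x_Q+jr_Q$ with $j \in \mathbb Z$ and $|j| \leq 20$. If $\sum \varepsilon_Q^2<\infty$, then $h$ agrees near $0$ with an element of $W_2$.
\end{proposition}

\begin{proof}
Decreasing $r_0$, we may assume that all $\varepsilon_Q$ are small. Put
$$
P_Q=(x_Q-r_Q,x_Q+r_Q) \times (r_Q/2,2r_Q) \subset \mathbb U.
$$
These rectangles have bounded overlap and equal hyperbolic area. On $N=(-1/2,1/2) \times (0,r_0)$, take a smooth partition of unity $\{\chi_Q\}$ subordinate to them with $|\nabla \chi_Q| \leq C/r_Q$. Define
$$
F=\sum_Q \chi_QM_Q:N \to \mathbb U.
$$

Suppose that $P_Q$ meets $P_{Q'}$, with $r=r_Q \geq r_{Q'}$. Then $r_{Q'} \geq r/2$ and $|x_Q-x_{Q'}|<2r$. The seventeen points $x_Q+jr$ with $|j| \leq 8$ occur in the hypothesis for both $Q$ and $Q'$, and at most eight of them are exceptional. Using three of the others, we see that $M_Q^{-1} \circ M_{Q'}$ is within $C(\varepsilon_Q+\varepsilon_{Q'})$ of the identity of ${\rm PSL}(2,\mathbb R)$ in the coordinate $(z-x_Q)/r$. Every $M \in {\rm PSL}(2,\mathbb R)$ satisfies $|M''/M'| \leq 2/y$ on $\mathbb U$. Hence, on $P_Q \cap P_{Q'}$,
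$$
r^{-1}|M_{Q'}-M_Q|+|M_{Q'}'-M_Q'| \leq C(\varepsilon_Q+\varepsilon_{Q'})|M_Q'|.
$$
Let $\hat \varepsilon_Q$ be the sum of the $\varepsilon_{Q'}$ for which $P_{Q'}$ meets $P_Q$. Differentiating $F-M_Q=\sum \chi_{Q'}(M_{Q'}-M_Q)$, we obtain
$$
|\bar \partial F|+|\partial F-M_Q'| \leq C\hat \varepsilon_Q|M_Q'| \quad \text{on } P_Q \cap N.
$$
Thus $\mu=\bar \partial F/\partial F$ satisfies $|\mu| \leq 1/2$ and
$$
\iint_N \frac{|\mu|^2}{y^2}\,dxdy \leq C\sum_Q \varepsilon_Q^2<\infty.
$$

Next, we identify the boundary values. Take three nonexceptional points $x_i$ for $Q$. The center of the ideal triangle with vertices $M_Q^{-1}(h(x_i))$ is at bounded hyperbolic distance from every point of $P_Q$, and $M_Q$ maps it to the center of the triangle with vertices $h(x_i)$. Therefore,
$$
|M_Q-h(x_Q)| \leq C\big(h(x_Q+20r_Q)-h(x_Q-20r_Q)\big) \quad \text{on } P_Q.
$$
It follows that $F$ extends continuously to $(-1/2,1/2)$ with boundary values $h$.

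Extend $\mu$ by $0$ to $\mathbb U$, and let $G$ be a quasiconformal self-map of $\mathbb U$ fixing $\infty$ with this dilatation. Its boundary map belongs to $W_2$. The function $\varphi=F \circ G^{-1}$ is holomorphic on $G(N)$, takes values in $\mathbb U$, and has real boundary values near $G(0)$. By reflection, it is analytic at $G(0)$, and $\varphi'(G(0))>0$ by the Hopf lemma. Near this point, its restriction to $\mathbb R$ agrees with a smooth diffeomorphism $g$ of $\mathbb R \cup \{\infty\}$. Then $h$ agrees near $0$ with the boundary map $g \circ G \in W_2$.
\end{proof}

\end{document}
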